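# Rational convexity of singular isotropic sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every compact subanalytic subset of $\mathbb C^n$ that is isotropic for a Kähler form is rationally convex, whatever its singularities. So is every smooth closed immersed Lagrangian without triple points, whatever its double points. With triple points, a smooth immersed Lagrangian torus can fail to be rationally convex.

## 1. Introduction

A compact set $K\subset\mathbb C^n$ is *rationally convex* if each $p\notin K$ is a zero of a polynomial with no zero on $K$. Throughout, $\omega=dd^c\phi$ is a smooth Kähler form on $\mathbb C^n$.

### Previous results

Rational convexity is known for the following closed submanifolds:

- embedded isotropic submanifolds (Duval [Du], Duval–Sibony [DS]);
- immersed Lagrangians with transverse double points (Gayet [Ga]);
- immersed Lagrangians with quadratic self-tangencies (Duval–Gayet [DG]);
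- Lagrangian surfaces with transverse double points and open Whitney umbrellas (Shafikov–Sukhov [SS]).

To my knowledge these are the strongest results of this kind. Each allows at most finitely many singular points, of prescribed types. Mitrea [Mi] treats finitely many arbitrary self-intersections, but assumes local polynomial convexity and isotropy for a suitably degenerate form. Gupta–Sahu [GS] determine when the converse of Gayet's theorem holds.

### New results

Call $K$ *tame* if a $C^2$ diffeomorphism defined near $K$ maps it onto a subanalytic set. Call $K$ *isotropic* if it is a finite union of locally closed $C^1$ submanifolds on which $\omega$ vanishes.

**Theorem A.** *Every compact tame isotropic subset of $\mathbb C^n$ is rationally convex.*

**Corollary B.** *Let $M$ be a closed manifold and $\iota:M\to\mathbb C^n$ a smooth map with $\iota^*\omega=0$. Then $\iota(M)$ is rationally convex in each of the following cases:*

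*(a) $M$ and $\iota$ are real analytic;*

*(b) there are a finite set $\Sigma\subset M$ and $c,N>0$ such that, with $s(x)=\min(1,\operatorname{dist}(x,\Sigma))$,*
$$|\iota(x)-\iota(x')|\ge c\,s(x)^N\operatorname{dist}(x,x')\qquad(x,x'\in M).$$

Case (b) contains the four results listed above; the immersions of [DG] satisfy it with $N=2$. It allows isolated self-intersections of any multiplicity and any finite order of contact. Case (a) also allows singular sets of positive dimension.

For smooth immersions with no finiteness assumption, we determine exactly which multiplicities are harmless.

**Theorem C.** *Let $\iota:M\to\mathbb C^n$ be a smooth Lagrangian immersion of a closed manifold. If no point has more than two preimages, then $\iota(M)$ is rationally convex.*

**Theorem D.** *For every $n\ge2$ there is a smooth immersion of the $n$-torus in $\mathbb C^n$, Lagrangian for the standard form and at most three-to-one, whose image is not rationally convex.*

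The main new ingredient in Theorem A is Proposition 4. It produces functions with very large Levi form near one stratum and with gradient tangent to all strata. From [Ga, DG] I take the ideas of using potentials whose $d^c$ vanishes along $K$ and of adding exponentials with matching phases. The use of a quantitative Sard theorem in Theorem C is inspired by Donaldson [Do].

**Conventions.** We set $d^c=i(\bar\partial-\partial)$. Distances and Hessians $D^2$ are Euclidean. Gradients are taken for the Kähler metric $g$, so that $d^cw=\omega(\nabla w,\cdot)$. Inequalities for $D^2$ and $dd^c$ are meant in the sense of distributions. We write $\|v\|=\sup|v|+\operatorname{Lip}v$. Positive constants $c,C$ may change from line to line.

## 2. Tame sets

In §§2–4, $K$ is compact, tame and isotropic, of dimension $m$. By Baire's theorem, $\omega$ vanishes on every $C^1$ submanifold contained in $K$.

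By Parusiński [P2], the subanalytic model of $K$ has a Lipschitz stratification in the sense of Mostowski. Transporting it gives compact sets
$$\emptyset=K^{-1}\subset K^0\subset\dots\subset K^m=K,$$
where each stratum $S^j=K^j\setminus K^{j-1}$ is empty or a $j$-dimensional $C^2$ submanifold. Let $T_a$ be the tangent space at $a$ to the stratum through $a$. Put $\delta_j=\min(1,\operatorname{dist}(\cdot,K^j))$.

A vector field is *tangent* if its value lies in $T_a$ at every $a\in K$ where it is defined. An identity of 1-forms holds *along $K$* if it holds on every $T_a$. By isotropy, if $\nabla w$ is tangent then $d^cw=0$ along $K$.

A *primitive* of a 1-form $\lambda$ is a continuous function $\theta$ on an open subset of $K$, of class $C^1$ on strata, with $d\theta=\lambda$ along $K$.

We use three standard facts, all invariant under $C^2$ diffeomorphisms.

**(S1)** If $K^{j-1}\subset Z\subset K^j$, every tangent field $v$ on $Z$ extends to a tangent field on $K$ of norm at most $C\|v\|$. This is the extension property of Lipschitz stratifications [P1, Proposition 1.5], [P2].

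**(S2)** Each $S^j$ is a finite union of *pieces* $\Gamma$ in which any two points $a,a'$ are joined by a path of length at most $C|a-a'|$ [Ku].

**(S3)** The form $d^c\phi$ has local primitives on $K$. Two primitives of the same form differ by a locally constant function.

For (S3), triangulate the subanalytic model. A subanalytic loop in a star bounds a subanalytic 2-chain, on which $\omega$ vanishes. By Stokes' formula [Pw], integration along subanalytic paths defines a primitive. It is continuous because points close to a given point are joined to it by short paths.

Let $P_a$ be the $g_a$-orthogonal projection onto $T_a$. Put $N_a=1-P_a$ and $B_a(v,v')=g_a(N_av,v')$, a nonnegative symmetric form. Applying (S1) to $Z=K^{j-1}\cup\{a\}$ gives, for $a\in S^j$ and $e\in T_a$, tangent fields $v_e$, linear in $e$, with
$$v_e(a)=e,\qquad \|v_e\|\le C|e|/\delta_{j-1}(a).\tag{1}$$
Consequently
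$$|N_a-N_{a'}|\le C|a-a'|/\delta_{j-1}(a)\qquad(a,a'\in S^j).\tag{2}$$
Integrating (2) along the paths of (S2) gives
$$|N_a(a'-a)|\le C|a-a'|^2/\delta_{j-1}(a)\qquad(a,a'\text{ in one piece of }S^j).\tag{3}$$

**Lemma 1.** *(a) For each integer $k$ there is $C$ such that every $E\subset K$ with at most $k$ points carries a tangent field $\xi$ with $|\xi|\le C$ and*
$$\Big|\xi(z)-\xi(z')-(z-z')\log\frac1{|z-z'|}\Big|\le C|z-z'|.$$

*(b) There are $C,\epsilon>0$ such that the following holds for small $t$. If $z,z'\in K$ lie within $t$ of $K^j$, there are $C^1$ paths $\sigma,\sigma':[0,1]\to K$ from points of $K^j$ to $z,z'$, of length at most $Ct^\epsilon$, with $|\sigma-\sigma'|\le C|z-z'|$. Each path stays in one stratum after time $0$.*

*Proof.* Both statements are invariant under $C^2$ diffeomorphisms; for (a), use $s^2\log(1/s)=O(s)$. So we work in the subanalytic model.

We use rectilinearization followed by reduction to normal crossings [BM, Theorems 0.2 and 4.4], in the following form. Let $X$ be a bounded subanalytic set and let finitely many polynomials be given. Then $X$ is a finite union of sets $\pi((0,1]^l)$, with $\pi$ analytic near $[0,1]^l$, such that each polynomial pulls back to zero or to a monomial times a nowhere vanishing analytic function.

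(a) Apply this to a product of at most $k$ strata and to all real coordinates of the differences of two factors. Let $\Xi=\sum x_i\log(1/x_i)\,\partial/\partial x_i$. If $f$ is a monomial times a unit, then $\Xi f=f\log(1/|f|)+O(|f|)$. If $f$ is a coordinate of a vector $y$, this equals $f\log(1/|y|)+O(|y|)$. The components of $d\pi(\Xi)$, at a preimage of the tuple $E$, therefore give $\xi$.

(b) Apply it to quadruples $(z,z',a,a')\in S^i\times S^{i'}\times K^j\times K^j$ and to the polynomials $|z-z'|^2$ and $f=|z-a|^2+|z'-a'|^2$. Choose $a,a'$ with $f\le2t^2$, and a preimage $x$ of the quadruple. If $f\circ\pi\equiv0$, use constant paths. Otherwise some variable dividing $f\circ\pi$ is at most $Ct^\epsilon$ at $x$. Move this variable linearly to $0$. Then $f$ tends to $0$, and the monomial of $|z-z'|^2$ does not increase. ∎

## 3. Functions with tangent gradient

**Lemma 2.** *For each vector field $\eta$ on $\mathbb C^n$ with $\|\eta\|<\infty$ there is a compactly supported $w$ such that $\|w\|_{C^{1,1}}\le C\|\eta\|$, the field $\nabla w-\eta$ is tangent, and $w$ and $dw$ vanish on $\{\eta=0\}$.*

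In particular, for a Lipschitz 1-form $\beta$ we can solve $d^cw=\beta$ along $K$, with the same control of norm and support.

*Proof.* Cut $\eta$ off outside a fixed ball, normalize $\|\eta\|\le1$, and put $Y=\{\eta=0\}$. We treat the pieces one at a time, in order of increasing $j$, working with fields on $K\cup Y$. Suppose $\eta$ is already tangent on the union $Z$ of the pieces preceding $\Gamma\subset S^j$.

Extend $\eta|_Z$ to a tangent field $v$ by (S1). Replace $v(z)$ by its radial projection onto the ball of radius $|\eta(z)|$, and set $v=0$ on $Y$. It remains a tangent Lipschitz extension of $\eta|_Z$. The field $\eta-v$ vanishes on $Z\cup Y$, so it is $O(\delta_{j-1})$.

For $a\in\Gamma$ put $\nu(a)=N_a(\eta-v)(a)$. By (2) and (3), $\nu$ is Lipschitz and
$$g_a(\nu(a),a'-a)=O(|a-a'|^2)\qquad(a,a'\in\Gamma).$$
Also $|\nu|\le C\operatorname{dist}(\cdot,Z\cup Y)$. These are Whitney's $C^{1,1}$ conditions for the jet with value $0$ and gradient $\nu$ on $\Gamma$, and with value and gradient $0$ on $Z\cup Y$. Let $w_\Gamma$ be a Whitney extension.

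The field $\eta-v-\nabla w_\Gamma$ has bounded norm, vanishes on $Y$ and is tangent on $Z\cup\Gamma$. Continue with this field, and finally put $w=\sum w_\Gamma$. ∎

### A function with logarithmic Hessian

Let $t$ run over $e^{-1},e^{-2},\dots$. For each $t$ take a smooth partition of unity $(\varphi_x)$ of bounded overlap, indexed by a lattice, with $\operatorname{supp}\varphi_x\subset B(x,t/2)$ and $|D^k\varphi_x|\le C_kt^{-k}$.

If $\delta_m(x)>t$, put $Q_x=0$. Otherwise let $j$ be least with $\delta_j(x)\le t$, let $a_x\in S^j$ be a point of $K^j$ nearest to $x$, and put $Q_x(z)=\frac12B_{a_x}(z-a_x,z-a_x)$. Define
$$\psi_t=\sum_x\varphi_xQ_x,\qquad\psi=\sum_t\psi_t.$$
We have $|D^k\psi_t|\le C_kt^{2-k}$, so $\psi\in C^{1,1/2}$.

When $\delta_j(z)\le t<\delta_{j-1}(z)$, put
$$e_t(z)=\frac t{\delta_{j-1}(z)}+\sum_\Gamma\frac{\operatorname{dist}(z,\Gamma)}t,$$
summing over the pieces of $S^j$ within $2t$ of $z$. Summing geometric series gives $\sum_te_t(z)\le C$, uniformly in $z$. We claim that if $a$ is a point of $K^j$ nearest to $z$, then
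$$D^2\psi_t(z)=B_a+O(e_t(z)).\tag{4}$$

We may assume $e_t(z)<1/10$. If $z\in\operatorname{supp}\varphi_x$, then $a_x\in S^j$ and $|a_x-z|\le 3t/2$. The piece containing $a_x$ has a point within $2te_t(z)$ of $z$. Hence (3) gives $N_{a_x}(z-a_x)=O(te_t(z))$, and (2) gives $B_{a_x}=B_a+O(e_t(z))$. So $Q_x(z)=O(t^2e_t(z))$ and $dQ_x(z)=O(te_t(z))$. Leibniz's rule yields (4).

For $t<\delta_m(z)$, the function $\psi_t$ vanishes near $z$, except for at most one such $t$.

**Lemma 3.** *There is a Lipschitz field $\eta$ on $K$ such that $\nabla\psi-\eta$ is tangent.*

*Proof.* We use the finiteness principle of Fefferman–Shvartsman [FS, Theorem 1.1]. It says that a map from a metric space to the nonempty compact convex subsets of $\mathbb R^{2n}$ has a Lipschitz selection, provided its restrictions to sets of at most $2^{2n}$ points have selections with a common Lipschitz constant. We apply it to $z\mapsto(\nabla\psi(z)+T_z)\cap\overline B(0,C)$. Thus it suffices to construct $\eta$, with $\|\eta\|\le C$, on a set $E\subset K$ of at most $2^{2n}$ points.

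Put
$$e_t^E=\sum_{z\in E}e_t(z)+\sum_{z\ne z'\in E}\min\Big(\frac{|z-z'|}t,\frac t{|z-z'|}\Big).$$
Then $\sum_te^E_t\le C$. We define tangent fields $Y_t$ on $E$ as follows.

If $e_t^E\ge1/10$, put $Y_t=0$. Otherwise the relation $|z-z'|\le t$ is an equivalence relation on $E$. In each class choose a point $z_0$, let $a$ be associated with $(z_0,t)$ as in (4), and use (1) to set
$$Y_t(z)=v_{P_a(z-z_0)}(z).$$
For $z,z'$ in this class, (1), (4) and the bound on $D^3\psi_t$ give
$$Y_t(z)-Y_t(z')=P_a(z-z')+O(e_t^E|z-z'|),$$
$$\nabla\psi_t(z)-\nabla\psi_t(z')=N_a(z-z')+O(e_t^E|z-z'|).$$
The variation of $g$ contributes $O(t|z-z'|)$, which is absorbed because $t\le e_t^E$.

Thus for every $t$ the field $V_t=\nabla\psi_t+Y_t$ satisfies $|V_t|\le Ct$ and
$$V_t(z)-V_t(z')=z-z'+O(e_t^E|z-z'|)\qquad\text{if }|z-z'|\le t.$$
(This is trivial when $e_t^E\ge1/10$.) Summing over $t$, the field $V=\sum V_t$ is bounded and
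$$V(z)-V(z')=(z-z')\log\frac1{|z-z'|}+O(|z-z'|).$$
Take $\eta=V-\xi$, with $\xi$ from Lemma 1(a). ∎

**Proposition 4.** *Let $A\subset S^j$ be compact and $1<\alpha<2$. There is a compactly supported function $I\ge0$, of class $C^{1,\gamma}$ for some $\gamma>0$, such that $\nabla I$ is tangent, $I=0$ on $K^j$, and $dd^cI\ge-C\omega$. Near $A$,*
$$I\ge c\,\delta_j^\alpha,\qquad dd^cI\ge c\,\delta_j^{\alpha-2}\omega.$$

*Proof.* Let $A'$ be a compact neighbourhood of $A$ in $S^j$. For $a\in A'$ and small $y$, sum (4) at $a$ over $t\ge|y|$, using $|D^3\psi_t|\le C/t$. For $t<|y|$ use $|d\psi_t|\le Ct$. This gives
$$d\psi_{a+y}-d\psi_a=\log(1/|y|)\,B_a(y,\cdot)+O(|y|).$$
By integration,
$$\psi(a+y)-\psi(a)-d\psi_a(y)=\tfrac12\log(1/|y|)\,B_a(y,y)+O(|y|^2).$$
If $a+y\in A'$, then $N_ay=O(|y|^2)$. Hence Whitney's theorem gives $\psi^\circ\in C^{1,1}$ with the same 1-jet as $\psi$ on $A'$.

With $\eta$ from Lemma 3, the Lipschitz field $\eta-\nabla\psi^\circ$ is tangent on $A'$. Extend its restriction to $A'$ by zero on $K^{j-1}$, and then by (S1) to a tangent field $v$. Apply Lemma 2 to a Lipschitz extension of $\eta-\nabla\psi^\circ-v$, obtaining $w$. Then
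$$r=\psi-\psi^\circ-w$$
has tangent gradient and zero 1-jet on $A'$, and $r-\psi\in C^{1,1}$.

For $z\notin S^j$ near $A$, let $a\in A'$ be the nearest point of $K^j$. Put $y=z-a$, $\delta=|y|$ and $\ell=\log(1/\delta)$. Then $B_a(y,y)\asymp\delta^2$, and
$$r=\tfrac\ell2B_a(y,y)+O(\delta^2),\qquad dr=\ell B_a(y,\cdot)+O(\delta),\qquad D^2r\ge\ell B_a-C.$$
The last inequality follows by summing (4) at $z$. The scales below $\delta$ contribute nonnegative forms and summable errors.

By Cauchy–Schwarz, $dr\otimes dr/r\le2\ell B_a+C$. Therefore $I_0=r^{\alpha/2}$ satisfies
$$D^2I_0\ge\tfrac\alpha2r^{\alpha/2-1}\big((\alpha-1)\ell B_a-C\big).$$
Isotropy means that $T_a$ and $iT_a$ are $g$-orthogonal, so $B_a(e,e)+B_a(ie,ie)\ge g_a(e,e)$ for every vector $e$. On a small neighbourhood $O$ of $A$ we obtain
$$I_0\ge c\delta^\alpha,\qquad |dI_0|\le CI_0/\delta,\qquad dd^cI_0\ge cI_0\delta^{-2}\omega.$$

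We have $|dI_0|\le C\delta^{(\alpha-1)/2}$, and the local $C^{1/2}$ norm of $dI_0$ is $O(\delta^{-C})$. Hence $I_0\in C^{1,\gamma}$ for some $\gamma>0$. The inequality for $dd^cI_0$ extends across $S^j$ by a cutoff argument, because $dI_0$ tends to $0$ there.

Finally take $\kappa_0\in C_c^\infty(O)$ equal to $1$ near $A$. Subtract from it the function that Lemma 2 associates with $\nabla\kappa_0$. The result $\kappa$ is $C^{1,1}$, has tangent gradient, is compactly supported in $O$, and equals $1$ near $A$. Put $I=\kappa^2I_0$. Then
$$dd^cI\ge I_0\,(c\kappa^2\delta^{-2}-C|\kappa|\delta^{-1}-C)\,\omega\ge-C\omega.\qquad∎$$

## 4. Proof of Theorem A

Call a function $u$ on $\mathbb C^n$ *admissible* if:

- $u-\phi$ is compactly supported and $C^{1,\gamma}$ for some $\gamma>0$;
- $dd^cu\ge c\omega$ for some $c>0$;
- $\nabla u|_K$ is the sum of a Lipschitz field and a tangent field;
- $d^cu$ has local primitives on $K$.

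Fix $p\notin K$. We prove the following by induction on $j$.

**$(H_j)$** *There are an admissible $u$, an open set $\Omega\not\ni p$ and a pluriharmonic function $h$ on $\Omega$ such that, for $\rho=u-h$, the set $\{\rho\le0\}$ is compact, $K^j\subset\{\rho<0\}$, and $d^c\rho=0$ along $K\cap\Omega$.*

Statement $(H_m)$ implies the theorem. The function $\max(u,h)$, extended by $u$ outside $\Omega$, is plurisubharmonic. After mollification, its $dd^c$ is a smooth closed form $\omega'\ge0$ that vanishes near $K$ and is positive at $p$ and outside a compact set. For such a form, the sets $\{\operatorname{dist}(\cdot,\operatorname{supp}\omega')\ge s\}$, $s>0$, are rationally convex [DS, Theorem 1.1]. For small $s$ they contain $K$, and they omit $p$.

By (S3), $(H_{-1})$ holds with $u=\phi$ and $\Omega=\emptyset$. Assume $(H_{j-1})$.

### Step 1. Parameters

Put $\rho=+\infty$ outside $\Omega$. Adding a constant to $h$, we may assume that for some $b>0$ the set $\{\rho\le5b\}$ is compact and $\rho<-b$ on $K^{j-1}$. Then $A=K^j\cap\{\rho\ge-b\}$ is a compact subset of $S^j$. If it is empty, we are done.

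Fix $0<\epsilon<1$ smaller than the Hölder exponent of $du$ and the exponent in Lemma 1(b). Put $\alpha=1+\epsilon/10$. Take $I$ from Proposition 4, multiplied by a small positive constant so that $u_1=u+I$ is admissible. Put $\rho_1=\rho+I$.

Let $t\to0$; constants below do not depend on $t$. Put $\tau=t^{1+\epsilon/5}$, so that
$$t^{1+\epsilon}\ll\tau\ll t^\alpha,\qquad t^{1+\epsilon}\tau^{-2}\ll t^{\alpha-2}.\tag{5}$$
Call a smooth function or form *negligible* if it and all its derivatives are $O(t^k)$ for every $k$.

Let $U'$ and $U$ be the open $t$- and $3t$-neighbourhoods of $A$. Choose a cutoff $0\le\kappa\le1$, equal to $1$ near $\overline{U'}$ and supported within $2t$ of $A$, with $|D^k\kappa|\le C_kt^{-k}$. We have
$$dd^cu_1\ge ct^{\alpha-2}\omega\quad\text{on }U.\tag{6}$$

### Step 2. An almost holomorphic function on $U$

By compactness, for a small fixed $r_0$ we can choose primitives $\theta$ of $d^cu$ on the balls of radius $3r_0$ in $K$, differing by constants on overlaps. Let $A'$ be a compact neighbourhood of $A$ in $S^j$. For $a\in A'$ define the complex affine function
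$$L_a(z)=u(a)+i\theta(a)+2\partial u_a(z-a).$$
Integrating $du+i\,d^cu=2\partial u$ along short paths in $S^j$ gives, for nearby $a,a'$,
$$|L_a(a')-L_{a'}(a')|\le C|a-a'|^{1+\epsilon},\qquad|dL_a-dL_{a'}|\le C|a-a'|^\epsilon.\tag{7}$$

The spaces $T_a$ are uniformly totally real. So there are complex quadratic forms $q_a$, with bounded coefficients, equal to $|v|^2$ on $T_a$. Let $s=\Lambda t$, with $\Lambda$ a large constant, and let $a$ run over a maximal $s$-separated subset of $A'$. Fix a cutoff $\varphi\ge0$, supported in $B(0,r_0)$ and equal to $1$ near $0$. On $U$ put
$$E_a(z)=\varphi(z-a)e^{-q_a(z-a)/s^2},\qquad F=\frac{\sum E_aL_a}{\sum E_a}.$$

To estimate $F$, let $z_0\in A$ and $z\in B(z_0,3t)$. Write $z_0-a=v+O(|v|^2)$ with $v\in T_a$, and put $R=|v|/s$. For the nonzero terms, $sR\le Cr_0$ and
$$q_a(z-a)/s^2=R^2+O\big((1+R)/\Lambda+sR^3\big).$$
For small $r_0$ this gives $|D^kE_a|\le C_kt^{-k}e^{-R^2/3}$ and
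$$\sum E_a=\sum\varphi(z-a)e^{-R^2}+O(1/\Lambda+s).$$
The sum on the right is bounded below, because some $a$ lies within $s$ of $z_0$. Fix $\Lambda$ so large that $|\sum E_a|\ge c$. Then (7) yields
$$|D^k(F-L_{z_0})|\le C_kt^{1+\epsilon-k}\quad\text{on }B(z_0,3t).\tag{8}$$
Only derivatives of $\varphi$ contribute to $\bar\partial F$, so $\bar\partial F$ is negligible.

Adding a constant to $\theta$ adds $i$ times that constant to $F$. Thus $\operatorname{Re}F$ is well defined on $U$, and $f=\operatorname{Im}F-\theta$ is well defined on $K\cap U$. By (8), $\operatorname{Re}F=u+O(t^{1+\epsilon})$. Hence
$$u_1-\operatorname{Re}F\ge ct^\alpha\quad\text{on }(U\setminus U')\cap\{\rho_1\ge-b/2\}.\tag{9}$$
Indeed, for a point of this set the nearest point of $K^j$ lies in $A$, so $\delta_j\ge t$.

### Step 3. The phase error

We claim that on each $K\cap B(z_0,3t)$, $z_0\in A$, we have $df=\beta$ along $K$ for a 1-form $\beta$, with
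$$|f|\le Ct^{1+\epsilon},\qquad\operatorname{Lip}f\le Ct^\epsilon,\qquad|\beta|\le Ct^\epsilon,\qquad\operatorname{Lip}\beta\le Ct^{\epsilon-1}.\tag{10}$$
The Lipschitz constants refer to the ambient distance.

By admissibility and (1), there is a 1-form $\lambda$ on $\mathbb C^n$ with $\|\lambda\|\le C$, equal to $d^cu$ along $K$, and with $\lambda_{z_0}=d^cu_{z_0}$ as covectors. By (8), the form $\beta=d\operatorname{Im}F-\lambda$ satisfies the last two bounds.

Put $\lambda^0=\lambda-\lambda_{z_0}$ and $\theta^0(z)=\theta(z)-\lambda_{z_0}(z-z_0)$. For $z,z'\in K\cap B(z_0,3t)$, take the paths $\sigma,\sigma'$ of Lemma 1(b). They stay within $Ct^\epsilon$ of $z_0$, where $\lambda^0=O(t^\epsilon)$.

Their starting points are joined in $S^j$ by a path of length $O(|z-z'|)$. So the values of $\theta^0$ at these points differ by $O(t^\epsilon|z-z'|)$. The ruled surface between $\sigma$ and $\sigma'$ has area $O(t^\epsilon|z-z'|)$. Stokes' formula, applied to mollifications of $\lambda^0$, gives
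$$\int_\sigma\lambda^0-\int_{\sigma'}\lambda^0=O(t^\epsilon|z-z'|).$$
Thus $\operatorname{Lip}\theta^0\le Ct^\epsilon$. Together with (8), this proves (10).

### Step 4. Gluing

Write $h=\operatorname{Re}H$ locally, with $H$ holomorphic. Since $d^c\rho=0$ along $K$, we can normalize $H$ near $K\cap\{\rho\le5b\}$ by $\operatorname{Im}H=\theta$ on $K$. Then $\zeta=F-H$ is well defined on $U\cap\{\rho<4b\}$, and
$$\operatorname{Re}\zeta=\rho+O(t^{1+\epsilon}),\qquad\operatorname{Im}\zeta=f\ \text{ on }K.$$

Fix smooth functions $k_0,k_1$ on $\mathbb R$ that vanish on $[2b,\infty)$, with $0\le k_0\le1$, and with $k_0=k_1'=1$ on $(-\infty,b]$. Put
$$G(\zeta)=\tau\log\big(k_0(\operatorname{Re}\zeta)+e^{\zeta/\tau}\big).$$
For real $x$ put
$$\chi(x)=G(x)+\tau^2k_1(x),\qquad\mu(x)=\min(1,e^{x/\tau}).$$
We use the principal branch of $G$ where $\operatorname{Re}\zeta<0$ or $|\operatorname{Im}\zeta|\le\tau$. Elsewhere the branch will not matter. On $\mathbb R$, the function $G$ is positive and increasing, and $G'\ge1/4$ on $[-\tau,\infty)$. Also $\operatorname{Re}G(\zeta)\le G(\operatorname{Re}\zeta)$.

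Define $u'=h+\chi(\rho_1)$ on $\Omega$, and $u'=u_1$ wherever $\rho_1\ge2b$. These definitions agree on the overlap, and $d^cu'=d^cu$ along $K$. On $(-\infty,b]$, the function $\chi$ is convex and $\chi'\ge\mu/2+\tau^2$. On $[b,\infty)$, both $\chi'-1$ and $\chi''$ are $O(\tau^2)$. Hence
$$dd^cu'\ge c\,(\mu(\rho_1)+\tau^2)\,dd^cu_1.\tag{11}$$
Since $\chi'(\rho_1)$ is Lipschitz, $u'$ is admissible.

Let $\Omega'$ be $\{\rho_1<0\}\cup U'$ with the points where $e^{\zeta/\tau}=-1$ removed. It omits $p$. On $\Omega'$ define
$$H'=H+\kappa G(\zeta)\ \text{ where }\rho<4b,\qquad H'=F\ \text{ where }\rho>3b.$$
On $\Omega'\cap U\setminus U'$ we have $\operatorname{Re}\zeta\le-ct^\alpha$, either by (9) or because $\rho_1<-b/2$. So $G(\zeta)$ is negligible there. Thus $H'$ is locally well defined up to imaginary constants, and $\rho'=u'-\operatorname{Re}H'$ and $\bar\partial H'$ are globally defined on $\Omega'$. They have three properties.

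**(i) $K^j\subset\Omega'$, and $\rho'=o(\tau)$ on $K^j$.** On $A$ this follows from (8) and (5), because $I=0$ there and $dG$ is bounded on $|\operatorname{Im}\zeta|\le\tau$. On $K^j\setminus A$ we have $\rho_1<-b$, so $\rho'=O(\tau^2)$.

**(ii) $W=\{\rho'\le\tau/6\}$ is compact in $\Omega'$.** At the removed points, $\rho'\to+\infty$. Every other boundary point lies outside $U'$ and has $\rho_1\ge0$. There are three cases.

- If it lies outside $U$, then $\rho_1=0$ and $\rho'=\chi(0)>\tau/2$.
- If it lies in $U$ and $\rho>3b$, then $\rho'\ge ct^\alpha$ by (9).
- Otherwise (9) gives $\operatorname{Re}\zeta\le\rho_1-\tau$, so $\rho'\ge G(\rho_1)-G(\rho_1-\tau)-O(\tau^2)>\tau/5$.

**(iii) On $W$, the form $\bar\partial H'$ is negligible and $|d\rho'|\le t^{-C}$.** On $W\cap U'\cap\{\rho<4b\}$ we have $\operatorname{Re}G(\zeta)=\chi(\rho_1)-\rho'\ge-2\tau$. So the argument of the logarithm has modulus at least $e^{-2}$, and each derivative of $G$ is bounded by a power of $1/t$. The contributions to $\bar\partial H'$ come from $\bar\partial F$, $d\kappa$ and $k_0'$. Each is negligible.

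### Step 5. Correcting the phase

On $K\cap U$ put $\vartheta=\kappa\operatorname{Im}G(\zeta)$ where $\rho<4b$, and $\vartheta=\kappa f$ where $\rho>3b$. Extend it by zero to $K$. On $K\cap\Omega'$ we have $\operatorname{Im}H'=\theta+\vartheta$, up to local constants. We now solve $d^cw=d\vartheta$ along $K$.

Write $\Phi(x,y)=\operatorname{Im}G(x+iy)$. For $|y|\le\tau$,
$$|D^k\Phi|\le C_k\mu(x)\tau^{1-k}\quad(k\ge1),\qquad|\partial_x^k\Phi|\le C_k\mu(x)|y|\tau^{-k}\quad(k\ge0).$$
The second bound follows from the first because $\Phi(x,0)=0$. Along $K$ we have
$$d\vartheta=\Phi\,d\kappa+\kappa\Phi_x\,d\operatorname{Re}\zeta+\kappa\Phi_y\,\beta,$$
with $\Phi$ and its derivatives evaluated at $(\operatorname{Re}\zeta,f)$. Where $\rho>3b$, read $\Phi(x,y)=y$.

Consider a ball of radius $\tau$ meeting $\operatorname{supp}\kappa$. On it, $\mu(\operatorname{Re}\zeta)$ and $\mu(\rho)$ are comparable to a constant $\mu_0$. By (8) and (10), on the part of $K$ in this ball the displayed 1-form has size at most $C\mu_0t^{1+\epsilon}/\tau$ and Lipschitz constant at most $C\mu_0t^{1+\epsilon}/\tau^2$.

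Extend each such form to its ball with the same bounds. Multiply by a partition of unity at scale $\tau$ with bounded overlap, apply Lemma 2 to each term, and sum. We obtain $w\in C^{1,1}$, supported in $U$, with
$$d^cw=d\vartheta\ \text{ along }K,\qquad|D^2w|\le C\mu(\rho)t^{1+\epsilon}\tau^{-2},\qquad|w|+\tau|dw|\le Ct^{1+\epsilon}.$$
Since $\mu(\rho)\le\mu(\rho_1)$, the estimates (5), (6) and (11) give
$$dd^c(u'+w)\ge c\tau^2\omega.\tag{12}$$

### Step 6. Making $H'$ holomorphic

Put $\rho''=\rho'+w$ and $D=\{\rho''<\tau/7\}$. By (ii), (iii) and (12), $D$ is relatively compact in $\Omega'$ and $\rho''$ is plurisubharmonic near $\overline D$. So $D$ is pseudoconvex.

By Hörmander's theorem [Hö, Theorem 4.4.2], there is a solution of $\bar\partial v=\bar\partial H'$ on $D$ with $\|v\|_{L^2}\le C\|\bar\partial H'\|_{L^2}$, where $C$ depends only on a bound for the diameter of $D$. By (iii), sublevel sets of $\rho''$ whose levels differ by a fixed multiple of $\tau$ have boundaries at least $t^C$ apart. Interior estimates therefore show that $v$ is negligible on $\{\rho''\le\tau/8\}$.

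For the same reason, there is a smooth cutoff $\kappa_1$, equal to $1$ on $\{\rho''\le\tau/9\}$ and supported in $\{\rho''<\tau/8\}$, such that $\kappa_1v$ is negligible. Lemma 2 gives $w'$, with $C^{1,1}$ norm $O(t^k)$ for all $k$, such that $d^cw'=-d(\kappa_1\operatorname{Im}v)$ along $K$. Set
$$u_*=u'+w+w',\qquad\Omega_*=\{\rho''<\tau/9\},\qquad h_*=\operatorname{Re}(H'-v)+\tau/10.$$

By (12), $u_*$ is admissible, and $d^cu_*$ has the local primitives $\theta+\vartheta-\kappa_1\operatorname{Im}v$. The function $h_*$ is pluriharmonic, and $d^c(u_*-h_*)=0$ along $K\cap\Omega_*$. Finally, on $\Omega_*$,
$$u_*-h_*=\rho'-\tau/10+o(\tau).$$
By (i) and (ii), this function is negative on $K^j$, and the set where it is at most $0$ is compact in $\Omega_*$. So $(H_j)$ holds for small $t$. Theorem A follows. ∎

## 5. Proof of Corollary B

(a) The image is subanalytic. Stratify $\iota$ so that it maps strata submersively onto strata. Then $\omega$ vanishes on the strata of the image, and Theorem A applies.

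(b) Outside the finite set $\iota(\Sigma)$, the image is an isotropic submanifold. It remains to prove tameness.

By the hypothesis and the inverse function theorem, there is $N_1>N+1$ with the following property. For $x\notin\Sigma$, the ball $U_x=B(\iota(x),c\,s(x)^{N_1})$ admits a smooth map $\pi_x$ into the $s(x)/2$-neighbourhood of $x$, such that $\pi_x\circ\iota=\mathrm{id}$ on $\iota^{-1}(U_x)$ and the first two derivatives of $\pi_x$ are $O(s(x)^{-N_1})$. For small $c$, the hypothesis also shows that intersecting balls $U_x$ have comparable radii.

Give $M$ an analytic structure and fix a large $k$. Choose an analytic map $\iota'$, very close to $\iota$ in $C^k$, with the same $k$-jets on $\Sigma$. Then $e=\iota'-\iota$ satisfies $|D^le|\le\varepsilon s^{k-l}$ for $l\le2$, with $\varepsilon$ as small as we wish.

Patch the maps $e\circ\pi_x$ using a Whitney partition of unity for a subfamily of the $U_x$ of bounded overlap covering $\iota(M\setminus\Sigma)$. If $k$ is large compared with $N_1$, the term supported in $U_x$ has $C^2$ norm $O(\varepsilon s(x))$. So the sum $\tilde e$ is $C^2$ on $\mathbb C^n$, has $C^2$ norm $O(\varepsilon)$, and satisfies $\tilde e\circ\iota=e$. The diffeomorphism $\mathrm{id}+\tilde e$ maps $\iota(M)$ onto the subanalytic set $\iota'(M)$. ∎

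## 6. Proof of Theorem C

We follow the scheme of [DG, §§1–2]. The new point is a choice of phases that keeps the two branches from cancelling by more than a polynomial factor.

**Setup.** Extend $\iota$ by the Euclidean normal exponential map to a local diffeomorphism on a thin disc bundle $\pi:\tilde M\to M$. Pull back $\phi$ and the complex structure, and let $r$ be the fibre distance to $M$. Fix $c_0>0$ such that $\iota$ is uniformly bi-Lipschitz on balls of radius $3c_0$. If $\tilde M$ is thin enough, no point has three preimages in it.

Fix a large integer $q$. A smooth function $f$ on $M$ has a formal holomorphic extension. Truncating it at order $q$ gives $\tilde f$ with
$$|\tilde f-f\circ\pi|\le C\sum_{l=1}^q|D^lf|\,r^l,\qquad|\bar\partial\tilde f|\le Cr^q\sum_{l=1}^{q+1}|D^lf|,$$
the derivatives being evaluated at the base point. Let $\theta$ denote local primitives of $d^c\phi|_M$, and let $F$ be the extension of $\phi+i\theta$. Then $dF=2\partial\phi$ at points of $M$, and strict plurisubharmonicity gives $\operatorname{Re}F\le\phi-cr^2$ near $M$.

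**Choice of phases.** Apply Dirichlet's approximation theorem to the periods of $d\theta$. It gives $0<\eta<1/10$ and arbitrarily large integers $k$ with the following property. There is a closed real form, locally written $df_0$, which is $O(k^{-\eta})$ with all derivatives, such that $\sigma=e^{i(k\theta+f_0)/2}$ is single valued on $M$. On $M\times M$ put
$$\Delta(x,x')=\sigma(x')\overline{\sigma(x)}\exp\Big(\frac{ik}2\int_{[\iota x',\iota x]}d^c\phi\Big).$$
Then
$$\Delta(x',x)=\overline{\Delta(x,x')},\qquad|d\Delta|\le C\big(k|\iota x-\iota x'|+k^{-\eta}\big).\tag{13}$$

Let $E$ be the set of pairs with $\operatorname{dist}(x,x')\ge c_0$ and $|\iota x-\iota x'|\le k^{-3/5}$. Let $M_\pm$ be the set of first coordinates of pairs in $E$ with $|\Delta\mp i|\le1/2$. We claim that $\operatorname{dist}(M_+,M_-)\ge ck^{-2/5}$.

Let $(x,x'),(y,y')\in E$ with $s=\operatorname{dist}(x,y)\le k^{-2/5}$. Since there are no triple points, compactness gives $\operatorname{dist}(x',y')<c_0$ for large $k$. Hence $\operatorname{dist}(x',y')\le C(s+k^{-3/5})$. Along the short geodesic between the two pairs, the difference of the two images is $O(k^{-3/5}+s^2)=O(k^{-3/5})$. By (13), $\Delta$ varies along it by at most $C(k^{2/5}s+k^{-1/5})$. This proves the claim.

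Choose $b:M\to[0,1]$, equal to $1$ near $M_+$ and to $0$ near $M_-$, with $|D^lb|\le C_lk^{2l/5}$.

We use Yomdin's quantitative Sard theorem [Yo]. If the derivatives of orders $1,\dots,l$ of a function on the unit ball of $\mathbb R^N$ are bounded by $1$, then its values on the set where its gradient is at most $\varepsilon<1$ are covered by $C(N,l)\varepsilon^{-N/l}$ intervals of length $\varepsilon$.

Let $E'\subset E$ be defined by $|\iota x-\iota x'|\le k^{-1-\eta/2}$. Apply the theorem in charts to $k^{-1}\arg\Delta$, with $l$ large. By (13), $\Delta(E')$ is covered by $k^{\eta/4}$ arcs of length $Ck^{-\eta/2}$. So for any fixed small $\tau_0>0$ and large $k$, there is $\tau\in(0,\tau_0)$ with
$$|1+\Delta^2e^{\pm i\tau}|\ge k^{-\eta/2}\quad\text{on }E',\text{ for both signs}.\tag{14}$$

**An almost holomorphic function.** Put $f=f_0+\tau b$ and
$$S(z)=\sum_{y\in\tilde M,\ \iota y=z}\kappa\big(k^{9/20}r(y)\big)\,e^{kF(y)+i\tilde f(y)},$$
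where $0\le\kappa\le1$ is smooth, equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$. The estimates above give $|\bar\partial S|e^{-k\phi}\le Ck^{1-q/20}$. We claim that
$$|S|e^{-k\phi}\ge k^{-2}\quad\text{on }\iota(M).\tag{15}$$

Let $z=\iota x$ with $x\in M$. If only $x$ contributes, the left side equals $1$. Otherwise let $y$ be the second preimage, and put $x'=\pi(y)$ and $r=|\iota x-\iota x'|$. The left side is $|1+\kappa Q|$, where
$$Q=\Delta(x,x')^2e^{i\tau(b(x')-b(x))}e^R,\qquad|R|\le C(kr^2+ar),\qquad\operatorname{Re}R\le-ckr^2+Car.$$
Here $a=k^{-\eta}+\tau k^{2/5}$ in general, and we may take $a=k^{-\eta}$ if $x'\in M_+\cup M_-$.

If $r>k^{-3/5}$ and $\tau_0$ is small, then $\operatorname{Re}R\le-ckr^2/2$, which gives (15).

If $r\le k^{-3/5}$, then $(x,x')\in E$, $\kappa=1$ and $R=o(1)$. When $\Delta$ is at distance more than $1/2$ from both $\pm i$, we get $|1+Q|\ge1/8$. Otherwise (13) shows that $x\in M_\pm$ and $x'\in M_\mp$, so we may take $a=k^{-\eta}$. In this case:

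- if $r>k^{-1-\eta/2}$, then $\operatorname{Re}R\le-ck^{-1-\eta}$;
- if $r\le k^{-1-\eta/2}$, then $R=O(1/k)$ and (14) applies.

This proves (15).

**Conclusion.** Let $p\notin\iota(M)$. For large $k$, $S(p)=0$. As in [DG, §1], solve the $\bar\partial$-equation on a large ball with weight $e^{-2k\phi}$, and use interior estimates on balls of radius $1/k$. This loses a power of $k$ depending only on $n$. So for large $q$ there is a holomorphic $S_1$ with $|S_1-S|e^{-k\phi}=o(k^{-2})$ on $\iota(M)\cup\{p\}$.

Let $P$ be the Levi polynomial of $\phi$ at $p$, so that $P(p)=\phi(p)$ and $\operatorname{Re}P\le\phi-c|z-p|^2$ near $p$. The same correction, applied to a cutoff of $e^{kP}$, gives a holomorphic $S_2$ such that $|S_2|e^{-k\phi}$ tends to $1$ at $p$ and to $0$ on $\iota(M)$.

By (15), $S_1-S_1(p)S_2/S_2(p)$ vanishes at $p$ and nowhere on $\iota(M)$. Approximate it by a polynomial vanishing at $p$. ∎

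## 7. Proof of Theorem D

It suffices to treat $n=2$ and then take the product with $n-2$ circles. The idea is to make the boundary of a holomorphic disc infinitely divisible in the homology of the image.

**Construction.** Let $\Gamma\subset\mathbb C$ be a smooth embedded closed curve containing $[-5,5]$. Take a connected threefold covering of $\Gamma\times\Gamma$. Over $Q=[-5,5]^2$, replace its three sheets by the Lagrangian graphs
$$\{x+i\nabla f_l(x):x\in Q\},\qquad l=0,1,2,$$
where the gradients are Euclidean, $f_0=0$, and $f_1,f_2$ are compactly supported in the interior of $Q$. This gives a Lagrangian immersion of the torus. It is at most three-to-one if the $f_l$ are $C^1$-small. Call its image $L$.

Take $\beta\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$, and $\beta_+\in C_c^\infty(0,3)$ equal to $1$ near $1$. Both are functions of $x_2$. Fix a small $\varepsilon>0$, and put $f_1=f_2=0$ for $x_1\le0$.

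For $k\ge1$, mark four equally spaced points $\frac1{k+1}=s_1<s_2<s_3<s_4=\frac1k$, and put $c=\varepsilon2^{-k}$. For $x_1$ near $s_1,s_2,s_3,s_4$, let $(f_1,f_2)$ equal, respectively,
$$(c\beta,c\beta),\qquad(c\beta_+,c\beta),\qquad(c\beta,2c\beta),\qquad(2c\beta,2c\beta).$$
Between consecutive marked points, interpolate by convex combinations, using a rescaled fixed smooth step function of $x_1$.

For $x_1\ge1$ put $f_1=f_2=\varepsilon b(x_1)\beta(x_2)$. Here $b$ is smooth, $b=1$ on $[1,2]$, $b'<0$ on $(2,3)$, and $b=0$ on $[3,\infty)$.

Adjacent definitions match. On the $k$-th strip, derivatives of order $l$ are $O(\varepsilon k^{2l}2^{-k})$. So $f_1$ and $f_2$ are smooth.

**The obstruction.** Let $P$ be a polynomial without zeros on $L$. Choose continuous branches $G_l$ of $\frac1{2\pi}\arg P(x+i\nabla f_l(x))$ on $Q$ that agree on $\partial Q$. The difference $G_{lm}=G_l-G_m$ is integer valued on $\{\nabla f_l=\nabla f_m\}$, hence constant on connected subsets of this set.

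Let $N_k$ be the value of $G_{10}$ on $\{1/k\}\times[-1,1]$. On the whole segment $x_1=1/k$ we have $\nabla f_1=\nabla f_2$, and this segment reaches $\partial Q$. So $N_k$ is also the value of $G_{20}$ on $\{1/k\}\times[-1,1]$. Now work in the $k$-th strip.

1. On $[s_1,s_3]\times\{1\}$ we have $\nabla f_1=0$. Hence $G_{10}(s_3,1)=N_{k+1}$.
2. On $[s_1,s_2]\times\{-1\}$ we have $\nabla f_2=0$, and on $\{s_2\}\times[-5,-1]$ we have $\nabla f_1=0$. Hence $G_{21}(s_2,-1)=N_{k+1}$.
3. On $[s_2,s_3]\times\{-1\}$ we have $\nabla f_2=\nabla f_1$. Hence $G_{21}(s_3,-1)=N_{k+1}$.
4. All gradients vanish on $\{s_3\}\times[-1,1]$, so $G_{20}=2N_{k+1}$ there. This value persists up to $s_4$, because $\nabla f_2=0$ on $[s_3,s_4]\times[-1,1]$.

Thus $N_k=2N_{k+1}$ for all $k$. The integer $N_1$ is divisible by every power of $2$, so $N_1=0$.

The holomorphic disc
$$D=\{(x_1+iy_1,0):2<x_1<3,\ \varepsilon b'(x_1)<y_1<0\}$$
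is disjoint from $L$ and has its boundary in $L$. Up to sign, the winding number of $P$ along $\partial D$ is $G_{10}(2,0)-G_{10}(3,0)=N_1=0$. By the argument principle, $P$ has no zero in $D$. Hence $L$ is not rationally convex. ∎
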